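\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem,geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hs}{\mathcal{H}^{n-1}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\U}{\mathbf{u}}
\newcommand{\SBV}{\mathrm{SBV}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Open optimal sets for monotone functionals of the Robin eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every nondecreasing lower semicontinuous function of the first $k$ Robin eigenvalues has a minimizer among the open subsets of $\R^n$ of given measure, for all $n\ge2$ and every positive boundary parameter. This includes the single eigenvalue $\lambda_k$, for which only a relaxed solution was known. The optimal set is bounded. Its boundary is rectifiable, satisfies an explicit area bound, and is Ahlfors regular when $n\ge4$. We also show that minimizers of $\lambda_k$ satisfy $\lambda_{k-1}=\lambda_k$ in every dimension, which settles the planar case.
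\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix $n\ge2$ and $\beta>0$. On a bounded Lipschitz set $\Om\subset\R^n$, the Robin problem
\[
-\Delta u=\lambda u\ \text{ in }\Om,\qquad \partial_\nu u+\beta u=0\ \text{ on }\partial\Om
\]
has eigenvalues $0<\lambda_1(\Om)\le\lambda_2(\Om)\le\dots\to\infty$. Their min-max characterization makes sense on any open set of finite measure (Section \ref{sec:relaxed}). We study the problem
\begin{equation}\label{pb}
\min\big\{F(\lambda_1(\Om),\dots,\lambda_k(\Om)):\ \Om\subset\R^n\text{ open},\ |\Om|=m\big\},
\end{equation}
assuming only that $F$ is nondecreasing and lower semicontinuous. The main example is $F=\lambda_k$.

\subsection{State of the art}

The ball minimizes $\lambda_1$, by the work of Bossel \cite{Bo} and Daners \cite{Da}, which Bucur and Giacomini extended to a free discontinuity setting \cite{BG10,BG15}. Two equal balls minimize $\lambda_2$ \cite{Ke}. For general $k$, Bucur and Giacomini \cite{BG19} obtained a relaxed minimizer of $\lambda_k$, namely a vector-valued function of $\SBV$ type with bounded support.

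The closest work to ours is that of Nahon \cite{Na}. He solved \eqref{pb}, with an Ahlfors regular boundary, when $F$ is Lipschitz, has positive one-sided derivatives in \emph{each} variable, and diverges with its last variable. He also proved that relaxed minimizers of $\lambda_k$ satisfy $\lambda_{k-1}=\lambda_k$ when $n\ge3$. The existence of an open minimizer of $\lambda_k$, and the multiplicity statement for $n=2$, were left open.

Nahon's proof bounds the vector of eigenfunctions from below on its support. That vector is then almost minimal for a Mumford--Shah type energy, and the methods of \cite{DCL,BL,CK} apply. The lower bound degenerates when a derivative of $F$ tends to zero, so this approach does not reach $\lambda_k$.

Under a perimeter constraint, Cito and Giacomini \cite{CG} minimized $\lambda_k$ among sets of finite perimeter with inner cracks. We use their geometric setting and their way of counting cracks twice. For Dirichlet conditions, minimizers of general monotone functionals were obtained among quasi-open sets in \cite{Bu,MP}.

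\subsection{Statements of the main results}

\begin{theorem}\label{main1}
Let $n\ge2$, $k\ge1$, $m>0$, and let $F:\{0<\lambda_1\le\dots\le\lambda_k\}\to\R$ be lower semicontinuous and nondecreasing for the componentwise order. Then \eqref{pb} has a solution $\Om$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Om$ is bounded and has finitely many connected components. Its boundary is rectifiable, and
\[\Hs(\partial\Om)\le\Big(\beta+\frac{\lambda_k(\Om)}{\beta}\Big)|\Om|.\]
\item The Robin form of $\Om$ has domain $H^1(\Om)$, and this space embeds compactly in $L^2(\Om)$.
\item There is $c=c(\Om)>0$ such that, for all $x\in\partial\Om$ and $0<r\le c$,
\[|\Om\cap B_r(x)|\ge cr^n,\qquad \Hs(\partial\Om\cap B_r(x))\le c^{-1}r^{n-1}.\]
\item For the same $x$ and $r$,
\[\Hs(\partial\Om\cap B_r(x))\ge cr^{n-1}\ \text{ if }n\ge4,\qquad \mathcal H^2(\partial\Om\cap B_r(x))\ge cr^{8/3}\ \text{ if }n=3.\]
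\end{enumerate}
Suppose moreover that $F(t\lambda)<F(\lambda)$ for all $\lambda$ and all $t\in(0,1)$, as is the case for $F=\lambda_k$. Then every solution of \eqref{pb}, and the support of every relaxed minimizer in the sense of \cite{Na}, coincides up to a Lebesgue null set with a solution satisfying \textup{(i)--(iv)}.
\end{theorem}

Thus strict monotonicity, Lipschitz regularity and coercivity of $F$ can all be dropped from the existence theorem of \cite{Na}. One conclusion of \cite{Na} is not extended in full: for $n=2,3$ and general $F$, we do not prove the lower Ahlfors bound $cr^{n-1}$.

The proof needs no lower bound on the eigenfunctions. It has four steps.
\begin{itemize}[label=\textbullet]
\item \textbf{Trimming.} If $\kappa>\beta+\lambda_k/\beta$, replacing a shape by the subset that minimizes perimeter minus $\kappa$ times volume increases none of $\lambda_1,\dots,\lambda_k$. This is our substitute for domain monotonicity. The computation is related to the known bound $\lambda_1\ge\beta h-\beta^2$, where $h$ is the Cheeger constant (see \cite{BFK}). The resulting inward minimality plays the role of Bucur's shape subsolutions \cite{Bu}.
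\item \textbf{Existence.} Trimmed shapes satisfy uniform perimeter and density estimates, which give compactness.
\item \textbf{Optimality.} The first variations of the energies of the eigenfunctions form a finite-dimensional space $W$. A perturbation whose cost lies in $W$ can be compensated by a diffeomorphism, up to a quadratic error.
\item \textbf{Regularity.} Near a piece of boundary of low density, the cost of drilling a hole lies almost in $W$. A hole of radius $\rho$ saves a volume of order $\rho^n$, and the quadratic error is of order $\rho^{2n-2}$. This is a contradiction when $n\ge3$. When $n=2$, we make the error small by spreading the compensation over many pieces of boundary.
\end{itemize}

Our second result removes the restriction $n\ge3$ from the multiplicity theorem of \cite{Na}.

\begin{theorem}\label{main2}
Let $n\ge2$, $k\ge2$ and $m>0$. Every minimizer of $\lambda_k$ of measure $m$, open or relaxed, satisfies $\lambda_{k-1}=\lambda_k$.
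\end{theorem}

Once the minimizer is known to be open, this follows by drilling a hole at a zero of the $k$-th eigenfunction, a perturbation already used at the end of \cite{Na}.

\section{Relaxed framework}\label{sec:relaxed}

We refer to \cite{AFP} for the spaces $BV$ and $\SBV$. \emph{Rectifiable} means Borel and countably $\Hs$-rectifiable, and inclusions between rectifiable sets are understood up to $\Hs$-null sets. For a set $E$ of finite perimeter, $E^{(1)}$ is its set of points of density one and $P(E;A)=\Hs(\partial^*E\cap A)$. A function $v\in\SBV_{\rm loc}(\R^n)$ has two traces $v^+,v^-$ on any rectifiable set $J$. We abbreviate
\[\int_Jf(v^\pm):=\int_J\big(f(v^+)+f(v^-)\big)\,d\Hs .\]
Suprema and oscillations of functions are essential ones, and $\|\cdot\|_p$ is the norm of $L^p(\R^n)$.

\begin{definition}
A \emph{shape} is a pair $D=(\Om,J)$, where $\Om$ is a Borel set of finite measure $|D|:=|\Om|$ and $J$ is rectifiable. We let $H(D)$ be the space of $v\in\SBV_{\rm loc}\cap L^2(\R^n)$ such that $v=0$ a.e.\ outside $\Om$, $J_v\subset J$, and
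\[Q_D(v):=\int|\nabla v|^2+\beta\int_J(v^\pm)^2<\infty.\]
The eigenvalues of $D$ are
\begin{equation}\label{minmax}
\lambda_j(D)=\inf_{V\subset H(D),\ \dim V=j}\ \max_{v\in V\setminus\{0\}}\frac{Q_D(v)}{\|v\|_2^2}\in[0,\infty].
\end{equation}
\end{definition}

Rescaling the test functions gives
\begin{equation}\label{scal}
\lambda_j(sD)\le\max(s^{-1},s^{-2})\,\lambda_j(D),\qquad s>0.
\end{equation}
The embedding $BV\subset L^{n/(n-1)}$, applied to $v^2$, gives
\begin{equation}\label{sob0}
\|v\|_{2n/(n-1)}^2\le C(n,\beta)\big(\|v\|_2\|\nabla v\|_2+Q_D(v)\big).
\end{equation}
By H\"older's inequality, $\lambda_1(D)\ge c(n,\beta,m)>0$ whenever $|D|\le m$.

For an \emph{open set} $\Om$, we define $\lambda_j(\Om)$ by the same formulas with $J=\partial\Om$, where $v^\pm$ are the approximate upper and lower limits. This is the usual definition on Lipschitz sets. If $\partial\Om$ is rectifiable, we identify $\Om$ with the shape $(\Om,\partial\Om)$. In general, choose countably many test functions that approach the infima \eqref{minmax}, and let $J$ be the union of their jump sets. Then $(\Om,J)$ is a shape whose eigenvalues are no larger than those of $\Om$.

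The \emph{relaxed competitors} of \cite{Na} are the functions $\U=(u_1,\dots,u_k)$ whose components are linearly independent elements of $H(D_\U)$, where $D_\U=(\{\U\ne0\},J_\U)$. The value $\lambda_j(\U)$ is given by \eqref{minmax} with $V$ restricted to the span of the components, so $\lambda_j(D_\U)\le\lambda_j(\U)$. A relaxed minimizer minimizes $F(\lambda_1(\U),\dots,\lambda_k(\U))$ under the constraint $|D_\U|=m$. In \cite{Na} the boundary term of an open set is charged only on $J_\U$, whereas we charge it on all of $\partial\Om$. We will minimize over all shapes, so our minimizers of $\lambda_k$ are optimal for both conventions.

\begin{definition}
A shape $D$ with $\lambda_k(D)<\infty$ is \emph{efficient} if no shape $D'$ satisfies both $|D'|<|D|$ and $\lambda_j(D')\le\lambda_j(D)$ for all $j\le k$.
\end{definition}

Given a rectifiable set $J$ and a set $E$ of finite perimeter, put
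\[\PP_J(E)=P(E;J^c)+\int_J1_E^\pm=P(E)+2\Hs(J\cap E^{(1)}),\qquad J_E=\partial^*E\cup(J\cap E^{(1)}).\]
If $D=(\Om,J)$ and $E\subset\Om$, we write $D|_E=(E,J_E)$.

\begin{definition}
Let $\kappa>0$. A shape $(\Om,J)$ is \emph{$\kappa$-trimmed} if $\Om$ has finite perimeter, $J=J_\Om$, and $\Om$ minimizes $E\mapsto\PP_J(E)-\kappa|E|$ among its subsets.
\end{definition}

\begin{lemma}\label{lsc}
For fixed $J$, the functional $\PP_J$ is lower semicontinuous under $L^1$ convergence.
\end{lemma}

\begin{proof}
$\PP_J$ is the supremum of the functionals $\PP_K$, where $K\subset J$ is a finite disjoint union of compact sets $K_i$, each contained in an entire Lipschitz graph $S_i$. Fix such a $K$, a limit set $E$, and $\eps>0$. Choose open sets $O_i\supset K_i$ with disjoint closures such that $P(E;\partial O_i)=0$ and $\sum_i\Hs(S_i\cap O_i\setminus K_i)\le\eps$. Let $S_i^\pm$ be the two sides of $S_i$. The functional
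\[A\mapsto P\Big(A;\R^n\setminus\bigcup_i\overline{O_i}\Big)+\sum_i\big(P(A\cap S_i^+;O_i)+P(A\cap S_i^-;O_i)\big)\]
is lower semicontinuous. It is at most $\PP_K(A)+2\eps$ for every $A$, and at least $\PP_K(E)$ for $A=E$. Let $\eps\to0$.
\end{proof}

\section{Monotone functionals}

\subsection{Trimming and a priori estimates}

\begin{proposition}\label{trim}
Let $D=(\Om,J)$ be a shape and let $\kappa>\beta+\lambda_k(D)/\beta$. There is $E\subset\Om$ such that $D|_E$ is $\kappa$-trimmed and $\lambda_j(D|_E)\le\lambda_j(D)$ for all $j\le k$.
\end{proposition}

\begin{proof}
A minimizing sequence for $\PP_J(E)-\kappa|E|$ among the subsets of $\Om$ has bounded perimeters. Since $|\Om|<\infty$, a subsequence converges in $L^1$, and Lemma \ref{lsc} gives a minimizer $E$. Comparison with the empty set gives $\Hs(J_E)\le\PP_J(E)\le\kappa|E|$. The functionals $\PP_{J_E}$ and $\PP_J$ agree on subsets of $E$, so $D|_E$ is $\kappa$-trimmed.

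Let $\Gamma=\partial^*E\setminus J$. If $A\subset\Om\setminus E$ and $\PP_J(A)<\infty$, then
\[\PP_J(E\cup A)=\PP_J(E)+\PP_J(A)-2\Hs(\Gamma\cap\partial^*A).\]
The minimality of $E$ therefore gives $2\Hs(\Gamma\cap\partial^*A)\le\PP_J(A)-\kappa|A|$.

Let $v\in H(D)$. Apply this inequality to the level sets $\{g>t\}$ of the $\SBV$ function $g=\min(v^2,M)1_{E^c}$, and integrate over $t>0$. By the coarea formula,
\[2\int_\Gamma\min(v^2,M)\,d\Hs\le\int|\nabla g|+\int_\Gamma\min(v^2,M)\,d\Hs+\int_Jg^\pm-\kappa\int g.\]
Use $\beta|\nabla g|\le(|\nabla v|^2+\beta^2v^2)1_{E^c}$ and let $M\to\infty$. With $\Lambda=\beta\kappa-\beta^2>\lambda_k(D)$, we obtain
\[\beta\int_\Gamma v^2\,d\Hs\le\int_{E^c}|\nabla v|^2+\beta\int_J\big((v1_{E^c})^\pm\big)^2-\Lambda\int_{E^c}v^2.\]
In particular the truncations of $v1_E$ converge in $BV$, so $v1_E\in H(D|_E)$, and
\[Q_{D|_E}(v1_E)\le Q_D(v)-\Lambda\|v1_{E^c}\|_2^2.\]
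Now let $V\subset H(D)$ be a $j$-dimensional space on which $Q_D(v)\le\lambda\|v\|_2^2$, with $\lambda<\Lambda$. For $v\in V$,
\[0\le Q_{D|_E}(v1_E)\le\lambda\|v1_E\|_2^2-(\Lambda-\lambda)\|v1_{E^c}\|_2^2.\]
Hence $v\mapsto v1_E$ is injective on $V$, and $\lambda_j(D|_E)\le\lambda$. Let $\lambda\downarrow\lambda_j(D)$.
\end{proof}

For a trimmed shape $(\Om,J)$, we denote by $\overline\Om$ the support of the measure $1_\Om\,dx$, and we set
\[\mu=(1_\Om^++1_\Om^-)\,\Hs|_J.\]
Then $\Hs|_J\le\mu\le2\Hs|_J$ and $\spt\mu\subset\overline\Om$.

\begin{proposition}\label{apriori}
Let $D=(\Om,J)$ be $\kappa$-trimmed, with $|D|>0$. There are $r_0\in(0,1)$ and $C>0$, depending only on $(n,\kappa)$, such that the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\mu(\R^n)\le\kappa|D|$, and $\mu(B_r(x))\le Cr^{n-1}$ for $r\le r_0$.
\item If $E\subset\Om$ has finite perimeter and $|E|\le|B_{r_0}|$, then $|E|^{(n-1)/n}\le CP(E;J^c)$.
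\item Every $g\in H(D)$ satisfies $\int_J|g^\pm|\le\|\nabla g\|_1+\kappa\|g\|_1$. If $g$ vanishes outside a ball of radius $r_0$, then also $\|g\|_{n/(n-1)}\le C\|\nabla g\|_1$.
\item $|\Om\cap B_r(x)|\ge r^n/C$ for $x\in\overline\Om$ and $r\le r_0$. Hence $\overline\Om$ is covered by at most $C|D|$ balls of radius $2r_0$.
\item $(H(D),Q_D)$ is a Hilbert space, compactly embedded in $L^2$. The $\lambda_j(D)$ are its eigenvalues, and they have $L^2$-orthonormal eigenfunctions $u_j$ with $\|u_j\|_\infty\le C(n,\beta,\lambda_j(D))$.
\end{enumerate}
\end{proposition}

\begin{proof}
Comparing $\Om$ with $\Om\setminus E$ gives, for every $E\subset\Om$ of finite perimeter,
\begin{equation}\label{sub}
\int_J1_E^\pm\le P(E;J^c)+\kappa|E|.
\end{equation}
The choices $E=\Om$ and $E=\Om\cap B_r(x)$ give (a). By \eqref{sub}, $P(E)\le2P(E;J^c)+\kappa|E|$, so (b) follows from the isoperimetric inequality when $r_0$ is small. Applying \eqref{sub} and (b) to the level sets of $|g|$ gives (c).

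For (d), the function $f(r)=|\Om\cap B_r(x)|$ is positive, and (b) gives $f^{(n-1)/n}\le Cf'$ for a.e.\ $r\le r_0$. Integrate, and then take a maximal $2r_0$-separated subset of $\overline\Om$.

Since $\mu$ and $|\Om|$ are finite, $Q_D^{1/2}$ controls the $BV$ norm and, by \eqref{sob0}, the $L^{2n/(n-1)}$ norm. This gives completeness and compactness; see also \cite[Section 3.1]{CG}. The space $H(D)$ is infinite-dimensional, because it contains $\phi1_\Om$ for every $\phi\in C_c^1$.

The $L^\infty$ bound is Moser's iteration, as in \cite{Na}. Let $u$ be an eigenfunction with eigenvalue $\lambda$, and suppose that $u\in L^p$ with $p\ge2$. Testing with $u\min(|u|,M)^{p-2}$ and letting $M\to\infty$ gives
\[\int|u|^{p-2}|\nabla u|^2+\beta\int_J|u^\pm|^p\le\lambda\int|u|^p.\]
The embedding $BV\subset L^{n/(n-1)}$ then yields $\|u\|_{pn/(n-1)}^p\le C(n,\beta,\lambda)\,p\,\|u\|_p^p$. Iterate from $p=2$.
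\end{proof}

\subsection{Existence of a relaxed minimizer}

\begin{proposition}\label{exist}
Let $D^i$ be shapes with $|D^i|\le m$ and $\lambda_j(D^i)\to\Lambda_j<\infty$ for all $j\le k$. There is an efficient shape $D$ with $|D|=m$ and $\lambda_j(D)\le\Lambda_j$ for all $j\le k$.
\end{proposition}

\begin{proof}
We first find a shape with $|D|\le m$ and $\lambda_j(D)\le\Lambda_j$. By Proposition \ref{trim}, we may assume that the $D^i$ are $\kappa$-trimmed for a fixed $\kappa$, and that $\limsup_i\lambda_j(D^i)\le\Lambda_j$. By Proposition \ref{apriori}(d), each $D^i$ consists of a bounded number of pieces of bounded diameter, at positive distance from each other. Translating these pieces while keeping them apart does not change the spectrum. So we may assume that all the $D^i$ lie in one ball.

The vectors $\U^i$ of the first $k$ eigenfunctions are bounded in $L^\infty$, their gradients are bounded in $L^2$, and $\Hs(J_{\U^i})\le\kappa m$. By Ambrosio's theorem \cite[Theorems 4.7 and 4.8]{AFP}, a subsequence converges in $L^2$ to some $\U\in\SBV$, with weak convergence of the gradients. The components of $\U$ are orthonormal, and $|D_\U|\le m$.

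For $\alpha\in\R^k$ and $\eps>0$, put $f(a)=(\alpha\cdot a)^2+\eps$. For $a\ne b$, the quantity $(f(a)+f(b))|\nu|$ is the supremum of $(V(a)-V(b))\cdot\nu$ over the continuous fields $V$ with $|V|\le f$. It is thus a jointly convex surface integrand, and its integral over the jump set is lower semicontinuous along our sequence \cite[Theorem 5.22]{AFP}. Letting $\eps\to0$ gives
\[Q_{D_\U}(\alpha\cdot\U)\le\liminf_iQ_{D^i}(\alpha\cdot\U^i).\]
Taking $\alpha\in\R^j\times\{0\}$, we get $\lambda_j(D_\U)\le\Lambda_j$.

The same argument shows that $\max_{j\le k}\lambda_j(D)/\Lambda_j$ attains its minimum among shapes with $|D|\le m$. This minimum lies in $(0,1]$. By \eqref{scal}, a shape of measure less than $m$ cannot achieve it. Hence a minimizer has measure $m$ and is efficient.
\end{proof}

\subsection{Regularity of minimizers}

This subsection proves the following statement, and then Theorem \ref{main1}.

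\begin{theorem}\label{reg}
Let $D=(\Om,J)$ be efficient. There is an open set $\Om^*$ satisfying \textup{(i)--(iv)} of Theorem \ref{main1} such that $|\Om\triangle\Om^*|=0$ and $\lambda_j(\Om^*)\le\lambda_j(D)$ for all $j\le k$.
\end{theorem}

By efficiency, the set $E$ of Proposition \ref{trim} equals $\Om$ up to a null set. We replace $D$ by $D|_\Om$, which is again efficient. By the same argument, $D$ is now $\kappa$-trimmed for every $\kappa>\beta+\lambda_k(D)/\beta$. We fix one such $\kappa$, and write $m=|D|$, $\lambda_j=\lambda_j(D)$ and $\U=(u_1,\dots,u_k)$.

From now on, constants may depend on $D$, and all radii are smaller than a fixed small fraction of $r_0$. The letter $v$ stands for $\alpha\cdot\U$ with $\alpha\in\mathbb S^{k-1}$. This function is bounded and satisfies
\begin{equation}\label{eq}
Q_D(v,\phi)=\int f\phi\quad\text{for all }\phi\in H(D),\qquad\text{where }f=\sum_j\alpha_j\lambda_ju_j,\quad|f|\le C.
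\end{equation}
For $x\in\overline\Om$, set
\[\theta(x,r)=\frac{\mu(B_r(x))}{r^{n-1}},\qquad L_v(x,r)=1+\frac1r\osc_{\Om\cap B_r(x)}v,\qquad G_v(x,r)=1+\frac1{r^n}\int_{B_r(x)}|\nabla v|^2,\]
and $L=\max_\alpha L_v$. Note that $\theta\le C$, that $L(x,r)\le C/r$, and that $sL_v(y,s)\le rL_v(x,r)$ whenever $B_s(y)\subset B_r(x)$.

\subsubsection*{Estimates on the eigenfunctions}
Part (b) of the next lemma is a potential estimate in the spirit of \cite{Mi}.

\begin{lemma}\label{est}
There are $C,C_*,\eps_1>0$ such that, for $x\in\overline\Om$ and $0<s\le r$:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $G_v(x,r)\le CL_v(x,2r)^2$;
\item $L_v(x,s)\le CL_v(x,r)\exp\big(C_*\int_s^r\theta(x,t)\frac{dt}t\big)$;
\item if $\theta(x,4r)\le\eps_1$, then $L_v(x,r)^2\le CG_v(x,4r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
All balls are centred at $x$. Let $g=\max(\pm(v-c),0)1_\Om$, where $c\in\R$, and let $0\le\phi\le1$ be a cutoff function. Test \eqref{eq} with $\phi^2g$. The boundary term is at most $C\int_J\phi^2g^\pm$, which we bound by Proposition \ref{apriori}(c). Young's inequality then gives
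\[\int\phi^2|\nabla g|^2\le C\int(\phi^2+|\nabla\phi|^2)g^2+C|\{\phi g>0\}|.\]
This proves (a). Proposition \ref{apriori}(c), applied to $(\phi g)^2$, also gives $\|\phi g\|_2\le C|\{\phi g>0\}|^{1/n}\|\nabla(\phi g)\|_2$. These two inequalities are all that De Giorgi's iteration uses, together with the usual interpolation from $L^2$ to $L^1$ (see \cite[Section 4.2]{HL}). We obtain, for every $c\in\R$,
\begin{equation}\label{DG}
\sup_{\Om\cap B_r}|v-c|\le Cr+Cr^{-n}\int_{\Om\cap B_{2r}}|v-c|.
\end{equation}

\emph{Proof of} (b). Put $\rho_i=2^{-i}r$, $L_i=L_v(x,\rho_i)$, $\theta_i=\theta(x,\rho_i)$ and $b_i=\theta_iL_i+\rho_i$. Fix $j\ge3$. Let $c$ be the mean of $v$ on $\Om\cap B_{\rho_j}$, and let $g=(v-c)1_\Om$. Testing \eqref{eq} with $\phi1_\Om$ shows that, in the sense of distributions on $\R^n$,
\[\Delta g=\dv(D^sg)+\nu,\qquad\nu=-f\,dx+\beta(v^++v^-)\Hs|_J.\]
For $i\le j$ we have $|g|\le\rho_iL_i$ on $B_{\rho_i}$. Therefore
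\[|D^sg|(B_{\rho_i})\le\rho_i^nb_i,\qquad|\nu|(B_{\rho_i})\le C\rho_i^{n-1}b_i.\]
Let $A_i=B_{\rho_i}\setminus B_{\rho_{i+1}}$ for $i\le j-3$, and $A_{j-2}=B_{\rho_{j-2}}$. Let $h_i$ be the Newtonian potential of $\dv(1_{A_i}D^sg)+1_{A_i}\nu$. Write $[h]_t=t^{-n-1}\inf_{c'\in\R}\int_{B_t}|h-c'|$.

The gradient of the Newtonian kernel is $O(|y|^{1-n})$. With Poincar\'e's inequality, this gives
\[[h_i]_t\le Ct^{-n}|D^sg|(A_i)+Ct^{1-n}|\nu|(A_i)\le Cb_i\qquad\text{for }t\ge\rho_i/2.\]
If $i\le j-3$, then $A_i$ is at distance at least $\rho_i/4$ from $B_{\rho_{j-1}}$, so $|\nabla h_i|\le Cb_i$ on that ball. Thus $[h_i]_r+[h_i]_{\rho_{j-1}}\le Cb_i$ for every $i\le j-2$.

The function $h=g-\sum_ih_i$ is harmonic in $B_r$, so $[h]_{\rho_{j-1}}\le C[h]_r\le CL_0+C\sum_ib_i$. By \eqref{DG},
\[L_j\le C+C[g]_{\rho_{j-1}}\le CL_0+C\sum_{i<j}\theta_iL_i.\]
This is trivially true for $j\le2$ as well. The discrete Gronwall inequality gives $L_j\le CL_0\exp(C\sum_{i<j}\theta_i)$. Since $\theta_0\le C$ and $\theta_i\le2^{n-1}\theta(x,t)$ for $t\in[\rho_i,2\rho_i]$, (b) follows.

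\emph{Proof of} (c). Let $E\subset\Om$ have finite perimeter, with $|E\cap B_{4r}|\le\frac12|B_{4r}|$, and put $p=P(E;B_{4r}\setminus J)$. We claim that
\[|E\cap B_{2r}|^{(n-1)/n}\le Cp.\]
This is clear if $p\ge\eps_1r^{n-1}$. Otherwise $P(E;B_{4r})\le C\eps_1r^{n-1}$. By the relative isoperimetric inequality, $e(t)=|E\cap B_t|$ then satisfies $e(4r)\le C\eps_1^{n/(n-1)}r^n$. Proposition \ref{apriori}(b) gives $e^{(n-1)/n}\le C_1(p+e')$ a.e.\ on $(2r,4r)$. If $e(2r)^{(n-1)/n}>2C_1p$, integration yields $e(4r)\ge r^n/C$, which is impossible for small $\eps_1$. This proves the claim.

Let $c$ be a median of $v$ on $\Om\cap B_{4r}$. Apply the claim to $\Om\cap\{v>t\}$ for $t>c$ and to $\Om\cap\{v<t\}$ for $t<c$. The coarea formula gives $\int_{\Om\cap B_{2r}}|v-c|\le Cr\int_{B_{4r}}|\nabla v|$, and \eqref{DG} concludes the proof.
\end{proof}

Fix $0<\eps_*\le1/4$, smaller than the volume of the unit ball of $\R^{n-1}$, such that $C_*\eps_*\le1/8$. By Lemma \ref{est}(b),
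\begin{equation}\label{growth}
L_v(x,s)\le C(r/s)^{1/8}L_v(x,r)\qquad\text{if }\theta(x,\cdot)\le\eps_*\text{ on }(s,r).
\end{equation}
We call $y$ a \emph{density point} if $\liminf_{t\to0}\theta(y,t)>\eps_*$. Since $J$ is rectifiable, $\mu$-almost every point is a density point.

\subsubsection*{The optimality condition}
Let $\gamma_1=\lambda_1/(2nm)$, $\gamma_2=2\lambda_k/m$, and
\[\Sigma=\mathbb S^{k-1}\times[0,\lambda_k]\times[\gamma_1,\gamma_2].\]
For $\sigma=(\alpha,\lambda,\gamma)\in\Sigma$, a shape $D'$ and $\U'\in H(D')^k$, put
\[\mathcal L_\sigma(D',\U')=Q_{D'}(\alpha\cdot\U')-\lambda\|\alpha\cdot\U'\|_2^2+\gamma|D'|.\]

\begin{lemma}\label{pen}
If $\frac12\le\|\alpha\cdot\U'\|_2^2\le2$ for all $\alpha\in\mathbb S^{k-1}$, then $\mathcal L_\sigma(D',\U')\ge\mathcal L_\sigma(D,\U)$ for some $\sigma\in\Sigma$.
\end{lemma}

\begin{proof}
Suppose not, and let $\delta=|D'|-m$. Taking $\lambda=\lambda_j$ and $\alpha\in\R^j\times\{0\}$, we get
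\[\lambda_j(D')<\lambda_j-\gamma_2\delta/2\ \text{ if }\delta\ge0,\qquad\lambda_j(D')<\lambda_j+2\gamma_1|\delta|\ \text{ if }\delta<0.\]
Rescale $D'$ to measure $m$. By \eqref{scal}, the eigenvalues are multiplied by at most $1+\delta/m$ in the first case, and by at most $1-|\delta|/(nm)$ in the second. By the choice of $\gamma_1$ and $\gamma_2$, the $j$-th eigenvalue of the rescaled shape is strictly below $\lambda_j$ for every $j\le k$. A slight further contraction contradicts efficiency.
\end{proof}

For $X\in C_c^1(\R^n;\R^n)$, let $\dv_JX$ be the tangential divergence on $J$, and define
\begin{align*}
w_X(\sigma)&=\int_\Om\Big((|\nabla v|^2-\lambda v^2+\gamma)\dv X-2\nabla v\cdot DX\nabla v\Big)+\beta\int_J(v^\pm)^2\dv_JX,\\
\EE_v(X)&=\int_\Om|DX|^2(1+|\nabla v|^2)+\int_J(v^\pm)^2|DX|^2.
\end{align*}
Suppose that $\|DX\|_\infty$ is small. By the change of variables and area formulas, transporting $(D,\U)$ by $\mathrm{id}+X$ changes $\mathcal L_\sigma$ by $w_X(\sigma)+O(\EE_v(X))$.

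Each $w_X$ is a polynomial of degree at most $3$ in $\sigma$. Hence
\[W=\{w_X:\ X\in C_c^1(\R^n;\R^n)\}\subset C(\Sigma)\]
is finite-dimensional, and in particular closed for the supremum norm $\|\cdot\|$. We fix a linear map $w\mapsto Y_w$ from $W$ to $C_c^1$ such that $w_{Y_w}=w$. It satisfies $\|DY_w\|_\infty\le C\|w\|$.

We record an estimate that will be used twice. Let $A\subset B_t(y)$ be a Borel set, with $y\in\overline\Om$, and let $\bar v$ lie between the infimum and the supremum of $v$ on $\Om\cap B_t(y)$. Then the contribution of $A$ to the integrals defining $w_X-\beta\bar v^2\int\dv_JX\,d\mu$ is at most
\begin{equation}\label{freeze}
Ct^nL_v(y,2t)^2\sup_A|DX|
\end{equation}
in absolute value. For the volume term this is Lemma \ref{est}(a). For the surface term, use $\mu(B_t(y))\le Ct^{n-1}$ and $|v^2-\bar v^2|\le CtL_v(y,t)$ on $\Om\cap B_t(y)$.

\begin{lemma}\label{hole}
There are $c_0,C_0>0$ with the following property. If $x\in\overline\Om$, $\rho\le c_0$ and $\|DX\|_\infty\le c_0$, then for some $\sigma\in\Sigma$,
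\[c_0\rho^nG_v(x,\rho)\le w_X(\sigma)+C_0\Big(\rho^{n-1}\sup_{\Om\cap B_{2\rho}(x)}v^2+\EE_v(X)+\rho^{n-1}\sup_{B_{2\rho}(x)}|DX|\Big).\]
\end{lemma}

\begin{proof}
Choose a ball $B$ centred at $x$, with radius in $(\rho,2\rho)$, such that $\Hs(J\cap\partial B)=0$. Replacing $(D,\U)$ by $(D|_{\Om\setminus B},\U1_{B^c})$ changes $\mathcal L_\sigma$ by at most
\[C\rho^{n-1}\sup_{\Om\cap B_{2\rho}(x)}v^2-\int_B|\nabla v|^2-\gamma_1|\Om\cap B|.\]
Now transport the new pair by $\mathrm{id}+X$. Its energy density differs from the old one only on $\overline B$. So this second step changes $\mathcal L_\sigma$ by at most
\[w_X(\sigma)+C\EE_v(X)+C\Big(\rho^{n-1}+\int_B|\nabla v|^2\Big)\sup_{B_{2\rho}(x)}|DX|.\]
For small $c_0$, the last gradient term is at most $\frac12\int_B|\nabla v|^2$, and Lemma \ref{pen} applies. Finally, $|\Om\cap B|\ge\rho^n/C$ by Proposition \ref{apriori}(d).
\end{proof}

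\subsubsection*{Density of the boundary in dimension $n\ge3$}
The next lemma says that the cost of a hole lies almost in $W$ wherever the boundary has low density. The vector field is the one from the monotonicity formula for varifolds \cite{Al}.

\begin{lemma}\label{free}
There is $\eps_0>0$ such that, if $x\in\spt\mu$ and $\theta(x,r)\le\eps_0$, then some $w\in W$ satisfies
\[|w(\sigma)-\bar v^2|\le CrL_v(x,r)^2\qquad\text{for all }\sigma\in\Sigma,\]
where $\bar v$ is the mean of $v$ on $\Om\cap B_r(x)$.
\end{lemma}

\begin{proof}
Choose a density point in $B_{r/2}(x)$ and take it as the origin. Put $s=r/4$ and
\[\ell=\sup\{t\le2s:\theta(0,t)\ge\eps_*\}>0.\]
Then $\theta(0,\ell)\ge\eps_*$, and $\theta(0,\cdot)\le\eps_*$ on $(\ell,2s]$. Also $\ell\le s/2$ if $\eps_0$ is small.

Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Set
\[X(y)=\phi(|y|)\,y,\qquad\phi(t)=\chi(t/s)\,(\ell^2+t^2)^{(1-n)/2}.\]
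Since $\phi'\le0$,
\[\dv_JX\ge(n-1)\phi+|y|\phi'\ge c\,\ell^{1-n}1_{B_\ell}-Cs^{1-n}1_{B_s}.\]
Hence $I:=\int\dv_JX\,d\mu\ge c\eps_*-C\eps_0\ge c\eps_*/2$ for small $\eps_0$.

Let $\tilde v$ be the mean of $v$ on $\Om\cap B_\ell$. Split $B_s$ into dyadic annuli and a central ball of radius in $[\ell,2\ell)$. Since $|DX(y)|\le C(\ell+|y|)^{1-n}$, the estimates \eqref{freeze} and \eqref{growth} give
\[|w_X-\beta I\tilde v^2|\le C\sum_{t=2^{-i}s\ge\ell}tL_v(0,2t)^2\le CsL_v(0,2s)^2\le CrL_v(x,r)^2.\]
As $|\tilde v^2-\bar v^2|\le CrL_v(x,r)$, we may take $w=w_X/(\beta I)$.
\end{proof}

\begin{proposition}\label{dens3}
Let $n\ge3$. For every $M>0$ there is $\eps>0$ with the following property. If $x\in\spt\mu$, $r\le\eps$ and $L(x,r)\le Mr^{-n/4}$, then $\theta(x,r)\ge\eps$.
\end{proposition}

\begin{proof}
Suppose that $\theta(x,r)<\eps$. We will choose a large $K\ge4$ and then a small $\eps$. The constants $C$ below depend on neither of them.

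\emph{Choice of a scale.} Let $G(t)$ be the symmetric matrix such that $\alpha\cdot G(t)\alpha=G_v(x,t)$ for unit vectors $\alpha$. We have $\mathrm{Id}\le G(t)\le Ct^{-2}\mathrm{Id}$ and $G(8t)\ge8^{-n}G(t)$. The product of the ratios $\det G(8t)/\det G(t)$ over $t=8^{-i}r$, $1\le i\le4k$, is at most $Cr^{-2k}$. So one of these ratios is at most $Cr^{-1/2}$. We fix the corresponding $t$, which is comparable to $r$. All eigenvalues of $G(8t)$ relative to $G(t)$ are at least $8^{-n}$, so
\[G_v(x,8t)\le Ct^{-1/2}G_v(x,t)\qquad\text{for all }\alpha.\]
By Lemma \ref{est}(a) and the hypothesis on $L$, we also have $G_v(x,t)\le Ct^{-n/2}$.

\emph{The cost of the hole.} Let $s=t/K$. If $\eps$ is small in terms of $K$, then $\theta(x,\cdot)\le\min(\eps_0,\eps_1)$ on $[s,r]$ and $\int_s^r\theta(x,\tau)\frac{d\tau}\tau\le1$. Lemma \ref{est}(b),(c) gives
\[L_v(x,s)^2\le CL_v(x,t/4)^2\le CG_v(x,t),\qquad L_v(x,2t)^2\le Ct^{-1/2}G_v(x,t).\]
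Let $w$ and $\bar v$ be given by Lemma \ref{free} at radius $s$. Then $\|w\|\le C+CK^{-1}t^{1-n/2}$, and for all $\sigma$,
\[\sup_{\Om\cap B_{2t}(x)}v^2\le2\bar v^2+8t^2L_v(x,2t)^2\le2w(\sigma)+C(K^{-1}+t^{1/2})\,t\,G_v(x,t).\]

\emph{Compensation.} Apply Lemma \ref{hole} with $\rho=t$ and $X=-2C_0t^{n-1}Y_w$. We have $\|DX\|_\infty\le Ct^{n-1}+CK^{-1}t^{n/2}$ and $\EE_v(X)\le C\|DX\|_\infty^2$. The terms in $w$ cancel, and for some $\alpha$,
\[c_0t^nG_v(x,t)\le C(K^{-1}+t^{1/2})\,t^nG_v(x,t)+Ct^{2n-2}+CK^{-2}t^n.\]
Since $G_v\ge1$ and $2n-2>n$, this is false when $K$ is large and $t$ is small.
\end{proof}

\subsubsection*{Density of the boundary in dimension two}
Here the quadratic error has the same order as the saved volume, so we need a cheaper compensation.

\begin{proposition}\label{dens2}
Let $n=2$. The set of points $x\in\spt\mu$ such that $\lim_{r\to0}\theta(x,r)=0$ is $\mathcal H^1$-negligible.
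\end{proposition}

\begin{proof}
Call $B=B_\ell(y)$ a \emph{stopping disc} if $y\in\spt\mu$, $\theta(y,\ell)\ge\eps_*$, and $\theta(y,\cdot)\le\eps_*$ on $(\ell,10\ell]$. We write $\ell_B=\ell$, $2B=B_{2\ell}(y)$ and $L_B=L(y,4\ell)$. Let $\bar v_B$ be the mean of $v$ on $\Om\cap B$.

\emph{Step 1: for each stopping disc there is a field $X_B$, compactly supported in $2B$, such that $w_B:=w_{X_B}$ satisfies}
\begin{equation}\label{act}
|w_B-\bar v_B^2|\le C\ell_BL_B^2,\qquad\EE_v(X_B)\le CL_B^2+C_1\ell_B^{-1}w_B\qquad\text{on }\Sigma.
\end{equation}
Take $y=0$. The image of $J\cap2B$ under $z\mapsto|z|$ has length at most $\mu(2B)\le\ell/2$. So there is a compact set $T\subset(\ell,2\ell)$ of length at least $\ell/4$ with $\mu(\{|z|\in T\})=0$. Concentrating the radial derivative near $T$, we find a radial function $\phi\in C_c^1(2B;[0,1])$ such that
\[\phi=1\text{ on }B,\qquad|\nabla\phi|\le C/\ell,\qquad\int|\nabla\phi|\,d\mu\le\eps_*/4.\]
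The field $X(z)=\phi(z)z$ satisfies $|DX|\le C$ and
\[I:=\int\dv_JX\,d\mu\ge\int\phi\,d\mu-2\ell\int|\nabla\phi|\,d\mu\ge\eps_*\ell/2.\]
Put $X_B=X/(\beta I)$. The first estimate in \eqref{act} is \eqref{freeze}. Lemma \ref{est}(a) gives $\EE_v(X_B)\le CL_B^2+C_1\ell^{-1}\bar v_B^2$, and the second estimate then follows from the first.

\emph{Step 2: let $\eps_2=10^{-4}\eps_*$. If $z\in\spt\mu$ and $\theta(z,r)\le\eps_2$, there are finitely many stopping discs, whose doubles are disjoint and contained in $B_r(z)$, such that}
\begin{equation}\label{count}
\sum_BL_B^{-2}\ge cL(z,r)^{-2},\qquad\ell_BL_B^2\le CrL(z,r)^2.
\end{equation}
Let $\eps_3=\eps_*/100$. Choose a density point $y_0\in B_{r/4}(z)$, and set
\[R=\sup\{t\le r/2:\theta(y_0,t)\ge\eps_3(t/r)^{1/2}\},\qquad a=\mu(B_R(y_0)).\]
Then $\eps_3R^{3/2}r^{-1/2}\le a\le\eps_2r$, so $R<r/8$. For $t\in(R,r/2]$ we have $\theta(y_0,t)\le\eps_3(t/r)^{1/2}$. Together with Lemma \ref{est}(b), this gives
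\[\mu(B_{4R}(y_0))\le8\min(a,\eps_3R),\qquad L(y_0,4R)\le CL(z,r).\]
For each density point $y\in B_R(y_0)$, let $\ell=\sup\{t\le3R:\theta(y,t)\ge\eps_*\}$. Then $\ell\le R/10$, so $B=B_\ell(y)$ is a stopping disc. Moreover $\ell\le b:=8a/\eps_*$, and $\theta(y,t)\le\min(\eps_*,8a/t)$ on $(\ell,3R]$. Thus
\[\int_\ell^{3R}\theta(y,t)\frac{dt}t\le\eps_*\log(b/\ell)+\eps_*,\]
and Lemma \ref{est}(b) gives $L_B\le C(a/\ell)^{1/8}L(z,r)$. This implies the second estimate in \eqref{count}. Since $\ell\le Ca$, it also implies $L_B^{-2}\ge c(\ell/a)L(z,r)^{-2}$.

By Vitali's lemma, we can select countably many of these discs, with disjoint doubles, such that the discs $B_{10\ell}(y)$ cover $\mu$-almost all of $B_R(y_0)$. Then $a\le10\eps_*\sum_B\ell_B$. A large finite subfamily satisfies \eqref{count}.

\emph{Step 3: a cheap compensation.} It suffices to show that, for each small $\delta>0$, the set
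\[Z=\{z\in\spt\mu:\ \theta(z,r)\le\eps_2\text{ for all }r\le\delta\}\]
is $\mathcal H^1$-negligible. Suppose that it is not. Choose $x_0\in Z$ such that $\mathcal H^1(Z\cap B_R(x_0))>0$ for all $R>0$. Constants may now depend on $\delta$.

By \eqref{growth}, $L(z,r)\le Cr^{-1/8}$ for $z\in Z$ and $r\le\delta$. In particular there is $\mathbf a\in\R^k$ such that $|\U-\mathbf a|\le CR^{7/8}$ on $\Om\cap B_R(x_0)$ for all small $R$. Put $w_0(\sigma)=(\alpha\cdot\mathbf a)^2$. We claim that for every $\eta\in(0,1)$ there are $X\in C_c^1(\R^2\setminus\{x_0\};\R^2)$ and $w'\in W$ such that
\begin{equation}\label{cheap}
\|w_X-w_0\|\le\eta,\qquad\EE_v(X)\le\eta+w'\quad\text{on }\Sigma.
\end{equation}
Fix a small $R$. Choose $R'\in(0,R)$ such that $Z'=Z\cap B_R(x_0)\setminus B_{R'}(x_0)$ has positive $\mathcal H^1$ measure. For all small $r$, there are then at least $c_R/r$ disjoint discs $B_r(z)$ with $z\in Z'$, and none of them contains $x_0$. Apply Step 2 in each of them. We obtain a finite family of stopping discs with disjoint doubles such that
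\[S:=\sum_BL_B^{-2}\ge c_R'\,r^{-3/4},\qquad\|w_B-w_0\|\le CR^{7/8}+Cr^{3/4}.\]
Let $p_B=L_B^{-2}/S$ and $X=\sum_Bp_BX_B$. Since $\sum_Bp_B=1$, the function $w_X$ satisfies the same bound as the $w_B$. Since the supports are disjoint, \eqref{act} gives
\[\EE_v(X)=\sum_Bp_B^2\,\EE_v(X_B)\le\frac CS+w',\qquad w':=C_1\sum_Bp_B^2\ell_B^{-1}w_B\in W.\]
Choosing first $R$ and then $r$ small proves \eqref{cheap}. As $W$ is closed, it also follows that $w_0\in W$.

\emph{Step 4: conclusion.} Fix $\eta$, $X$ and $w'$ as in \eqref{cheap}. For small $\rho$, set
\[X_\rho=-2C_0\rho\,(X+Y_{w_0-w_X})-12C_0^3\rho^2\,Y_{w'}.\]
In the following estimates, $C$ is independent of $\eta$, while the $O(\cdot)$ terms may depend on $X$ and $w'$. The third estimate uses that $X$ vanishes near $x_0$.
\begin{align*}
w_{X_\rho}&=-2C_0\rho\,w_0-12C_0^3\rho^2w',\\
\EE_v(X_\rho)&\le12C_0^2\rho^2(w'+C\eta)+O(\rho^4),\\
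\sup_{B_{2\rho}(x_0)}|DX_\rho|&\le C\eta\rho+O(\rho^2),\\
\sup_{\Om\cap B_{2\rho}(x_0)}v^2&\le2w_0+C\rho^{7/4}.
\end{align*}
Insert these in Lemma \ref{hole} at $x_0$. The terms in $w_0$ and $w'$ cancel, leaving $c_0\rho^2\le C\eta\rho^2+o(\rho^2)$. This is false for small $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reg}]
Suppose first that $n\ge3$. If $x\in\spt\mu$ and $\theta(x,r)\to0$, then \eqref{growth} gives $L(x,r)\le r^{-n/4}$ for small $r$. This contradicts Proposition \ref{dens3}, so there is no such point. If $n=2$, these points form a null set by Proposition \ref{dens2}.

On the other hand, $\Hs(J)<\infty$, so $\theta(x,r)\to0$ at $\Hs$-almost every $x\notin J$ \cite[Section 2.9]{AFP}. Hence, in every dimension, $J$ coincides with the closed set $\spt\mu$ up to an $\Hs$-null set.

Since $\partial^*\Om\subset J$, the function $1_\Om$ is a.e.\ constant on each component of $\R^n\setminus\spt\mu$. Let $\Om^*$ be the union of the components on which it equals $1$. Then $\Om^*$ is open and $|\Om\triangle\Om^*|=0$. Also $\partial\Om^*=\spt\mu$, because $\spt\mu\subset\overline\Om$. So $(\Om^*,\partial\Om^*)$ is the shape $D$ up to null sets, and it has the same eigenvalues.

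Proposition \ref{apriori}(a),(d) gives boundedness and (iii). It also gives the area bound in (i), on letting $\kappa\downarrow\beta+\lambda_k/\beta$. Every component $E$ of $\Om^*$ has finite perimeter and $P(E;J^c)=0$. So $|E|>|B_{r_0}|$ by Proposition \ref{apriori}(b), and there are finitely many components.

For (ii), it is clear that $H(D)\subset H^1(\Om^*)$. Conversely, let $g\in H^1(\Om^*)$ be bounded. As $\partial\Om^*$ is closed and has finite $\Hs$ measure, the extension of $g$ by zero belongs to $\SBV$ and jumps only on $\partial\Om^*$ \cite[Proposition 4.4]{AFP}. Proposition \ref{apriori}(c), applied to $g^2$, gives $Q_D(g)\le C\|g\|_{H^1(\Om^*)}^2$. Bounded functions are dense in $H^1(\Om^*)$ and $H(D)$ is complete, so the two spaces coincide. Compactness is Proposition \ref{apriori}(e).

It remains to prove (iv). If $n\ge4$, the hypothesis of Proposition \ref{dens3} always holds, because $L(x,r)\le C/r$. Let $n=3$ and $s=r^{4/3}$. If $\mu(B_r(x))\ge s^2$, there is nothing to prove. Otherwise $\int_s^r\theta(x,t)\frac{dt}t\le\frac12$, and Lemma \ref{est}(b) gives $L(x,s)\le C/r=Cs^{-3/4}$. Proposition \ref{dens3} at radius $s$ then gives $\mu(B_r(x))\ge\eps s^2=\eps r^{8/3}$.
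\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Write $\lambda(D)=(\lambda_1(D),\dots,\lambda_k(D))$. Let $D^i$ be a minimizing sequence for $F(\lambda(D))$ among all shapes of measure $m$ with $\lambda_k(D)<\infty$. We may assume that $\lambda_j(D^i)\to\Lambda_j\in(0,\infty]$ for each $j$. Let $p$ be the number of finite limits.

Apply Proposition \ref{exist} and Theorem \ref{reg} with $p$ in place of $k$. If $p=0$, apply them instead with $k=1$ to a constant sequence. We obtain an open set $\Om$ of measure $m$ that satisfies (i)--(iv), with $\lambda_j(\Om)\le\Lambda_j$ for all $j\le k$. The componentwise minimum of $\lambda(\Om)$ and $\lambda(D^i)$ converges to $\lambda(\Om)$. By lower semicontinuity and monotonicity,
\[F(\lambda(\Om))\le\liminf_iF\big(\min(\lambda(\Om),\lambda(D^i))\big)\le\liminf_iF(\lambda(D^i)).\]
So $\Om$ is optimal among shapes. By Section \ref{sec:relaxed}, it is optimal among open sets as well. Its first $k$ eigenfunctions, dilated if their support has measure less than $m$, form a relaxed competitor with no larger eigenvalues. Hence the minimal values over shapes, over open sets and over relaxed competitors are equal.

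Now assume that $F(t\lambda)<F(\lambda)$ for $t\in(0,1)$. Section \ref{sec:relaxed} associates with any open or relaxed minimizer a shape $D$ that has the same underlying set and no larger eigenvalues. This shape is optimal. It is also efficient: otherwise, dilating a shape of smaller measure and using \eqref{scal} would strictly decrease $F$. Theorem \ref{reg} concludes the proof.
\end{proof}

\section{The functional $\Om\mapsto\lambda_k(\Om)$}

\begin{proof}[Proof of Theorem \ref{main2}]
By the end of the previous proof, any open or relaxed minimizer of $\lambda_k$ yields an open minimizer $\Om$ that satisfies (i)--(iv), with the same $\lambda_k$ and no larger $\lambda_{k-1}$. It therefore suffices to treat $\Om$. Write $Q$ for its Robin form and $\lambda_j=\lambda_j(\Om)$, and suppose that $\lambda_{k-1}<\lambda_k$.

We first show that $u_k$ has no zero in $\Om$. The eigenfunctions are smooth in $\Om$. Suppose that $u_k(x)=0$ at some $x\in\Om$, and let $\Om_\rho=\Om\setminus\overline{B_\rho(x)}$ for small $\rho$. Let $v=g+tu_k$ with $g\in\operatorname{span}(u_1,\dots,u_{k-1})$. On $\overline{B_\rho(x)}$ we have $v^2\le C\|g\|_2^2+C\rho^2t^2$. So the restriction $v_\rho=v1_{\Om_\rho}$ satisfies
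\begin{align*}
Q_{\Om_\rho}(v_\rho)-\lambda_k\|v_\rho\|_2^2&\le-(\lambda_k-\lambda_{k-1})\|g\|_2^2+C\rho^{n-1}\big(\|g\|_2^2+\rho^2t^2\big)\\
&\le C\rho^{n+1}\|v\|_2^2 .
\end{align*}
Since $\|v_\rho\|_2^2\ge\frac12\|v\|_2^2$, we get $\lambda_k(\Om_\rho)\le\lambda_k+C\rho^{n+1}$. Dilate $\Om_\rho$ to measure $m$. By \eqref{scal}, the $k$-th eigenvalue of the resulting set is at most
\[(1-c\rho^n)(\lambda_k+C\rho^{n+1})<\lambda_k,\]
which is a contradiction.

The sign of $u_k$ is therefore locally constant on $\Om$. Multiplication by this sign preserves $H^1(\Om)$, the form $Q$ and the $L^2$ norm. Hence $|u_k|$ is an eigenfunction for $\lambda_k$, and it is positive on $\Om$. The function $|u_1|$ minimizes the Rayleigh quotient, so it is an eigenfunction for $\lambda_1<\lambda_k$. These two eigenfunctions must be orthogonal, but $\int_\Om|u_1||u_k|>0$. This contradiction proves that $\lambda_{k-1}=\lambda_k$.
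\end{proof}

\end{document}
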